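\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage[letterpaper,margin=1.08in]{geometry}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
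\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gr}{Gr}
\numberwithin{equation}{section}

\title{The duality defect conjecture in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\raggedbottom
\begin{abstract}
Let $X\subsetneq\PP^N$ be a smooth irreducible nondegenerate variety
over an algebraically closed field of any characteristic. We show that
$X^\vee$ is a hypersurface as soon as
$\dim X>\min\{2\codim X,\ \codim X+5\}$.
In particular, Landman's duality defect conjecture holds in every
codimension and every characteristic. We also show that, modulo the
hyperplane class, the cohomology ring of a dual defective variety
satisfies Poincar\'e duality, and that this duality is induced by
integral algebraic cycles.
\end{abstract}

\maketitle

\section*{Introduction}

The ground field is algebraically closed, of arbitrary characteristic.
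Consider a smooth irreducible nondegenerate variety $X\subsetneq\PP^N$,
its dual variety $X^\vee$, and its duality defect $k=\codim X^\vee-1$.
Landman's duality defect conjecture asserts that $k=0$ if
$\dim X>2\codim X$. Over $\CC$ it is implied by Hartshorne's conjecture
on complete intersections \cite{Hartshorne}.

Over $\CC$, Ein \cite[Theorem~3.4]{Ein} settled the case of codimension
two, and Jorgenson \cite{Jorgenson} obtained partial results in
codimensions three to five. The closest earlier work is that of Fedorov
\cite[Theorem~1 and Corollary~2]{Fedorov}. Again over $\CC$, he proved
that a positive defect satisfies $k\ge\dim X-2\codim X+2$, a bound
announced by Zak. He deduced that $k=0$ for $\dim X\ge3\codim X-2$,
and he proved the conjecture in codimension at most five.
We remove the restriction on the field and enlarge the range.

\begin{maintheorem}\label{thm:main}
Let $X\subsetneq\PP^N$ be a smooth irreducible nondegenerate variety
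over an algebraically closed field of any characteristic. If its
duality defect $k$ is positive, then
\[
 k\ge\dim X-2\codim X+2
 \qquad\text{and}\qquad
 \dim X\le\min\{2\codim X,\ \codim X+5\}.
\]
In particular, the duality defect conjecture holds in every
characteristic.
\end{maintheorem}

The second bound is attained by $\Gr(2,5)\subset\PP^9$ and by the
spinor tenfold in $\PP^{15}$. For every $r\ge2$, the Grassmannian
$\Gr(2,2r+1)$ projects isomorphically onto a variety of defect two with
$\dim X=\codim X+3$. So in infinitely many codimensions our bound is
within two of the optimal one. We do not close this gap. Over $\CC$, a
conjecture of Ionescu and Russo \cite{IR} would give the sharp
inequality $k\ge\dim X-\codim X-1$, which we do not prove.

Fedorov's argument rests on Larsen's theorem \cite{Larsen} and on the
work of Biran and Jerby \cite{BiranJerby} on the quantum cohomology of
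a hyperplane section. Neither is available in positive characteristic,
and $\ell$-adic cohomology cannot detect divisibility by the
characteristic. We use instead the following statement about algebraic
cycles, in which $h$ is the hyperplane class.

\begin{maintheorem}\label{thm:duality}
Let $X$ be as in Theorem~\ref{thm:main}, with $k>0$. Then
$\dim X-k=2m$ is even, and there are a class $\alpha\in\CH^{m+k}(X)$ and
a correspondence $\Delta\in\CH^m(X\times X)$ such that $h\alpha=0$ and
\[
 \gamma\equiv\Delta(\alpha\gamma)\pmod h
\]
for every $\gamma$ in the integral Chow ring or in the cohomology ring
of $X$. In particular, $H^*(X)/(h)$ is a Poincar\'e duality algebra
with top degree $2m$, and $\CH^j(X)=h\cdot\CH^{j-1}(X)$ for $j>m$.
\end{maintheorem}

This is an algebraic counterpart of
\cite[Theorem~A and Corollary~B]{BiranJerby}. It needs no assumption on
$b_2(X)$. The cycle $\alpha$ is modelled on the sum of the thimbles of a
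Lefschetz pencil whose vanishing cycles are zero. Given
Theorem~\ref{thm:duality}, the first inequality of
Theorem~\ref{thm:main} follows by Fedorov's divisibility argument
\cite[Lemma~1.2 and Proposition~1.3]{Fedorov}. The bound
$\dim X\le\codim X+5$ comes from a restriction on the abstract
variety $X$.

\begin{maintheorem}\label{thm:betti}
Let $X$ be as in Theorem~\ref{thm:main}. If
$b_2(X)=b_4(X)=b_6(X)=1$, then $X^\vee$ is a hypersurface.
\end{maintheorem}

The spinor tenfold shows that the condition on $b_6$ cannot be dropped.
The idea of comparing Chern characters in degree three on the conormal
variety is due to Fedorov \cite[Lemma~2.1]{Fedorov}, who treats the case
where $X^\vee$ is smooth. Our task is to control the locus where the
contact loci jump, without vanishing theorems or generic smoothness.

Section~\ref{sec:contact} describes the contact loci and their
degenerations. Section~\ref{sec:lower} contains the proofs of
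Theorem~\ref{thm:duality} and of the lower bound for $k$.
Theorem~\ref{thm:betti} is proved in Section~\ref{sec:chern}, and the
proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:end}.

\subsection*{Notation and conventions}

From now on $X\subsetneq\PP^N$ is smooth, irreducible and nondegenerate,
of dimension $n$, codimension $c$ and degree $d$, and we assume that
$k>0$. Put $\mathcal N=N_{X/\PP^N}$ and $E=\mathcal N(-1)$. Projective
bundles parametrize lines in the fibres. The conormal variety is
\[
 \cC=\PP(E^*)\subset X\times\PP^\vee,\qquad \PP^\vee=(\PP^N)^\vee.
\]
It is smooth of dimension $N-1$. Its projections are $p\colon\cC\to X$
and $q\colon\cC\to\PP^\vee$, and $A$, $B$ are the pullbacks of the two
hyperplane classes. We often omit pullbacks from the notation.

Fix a prime $\ell$ invertible in the ground field. We write $H^*(V)$
for cohomology with coefficients in $\QQ_\ell$, and $b_j(V)$, $\chi(V)$
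for the Betti numbers and the Euler characteristic. We use intersection
theory as in \cite{Fulton}, the weak Lefschetz theorem, and the hard
Lefschetz theorem \cite[Th\'eor\`eme~4.1.1]{Deligne}.

Two further facts hold in every characteristic. The first is Zak's
inequality \cite[Ch.~I, Corollary~2.5]{Zak}
\begin{equation}\label{eq:zak}
 k\le c-1.
\end{equation}
The second is Barth's theorem:
\begin{equation}\label{eq:barth}
 H^j(\PP^N)\xrightarrow{\ \sim\ }H^j(X)\qquad\text{for }j\le n-c.
\end{equation}
Indeed, as in \cite{Hartshorne}, the self-intersection formula shows
that $h^c\gamma$ comes from $\PP^N$ for every $\gamma\in H^j(X)$, and
multiplication by $h^c$ is injective in this range.

\section{Contact loci}\label{sec:contact}

\subsection{The conormal variety}\label{subsec:conormal}

In positive characteristic we must first check reflexivity. This is an
application of the compatibility of the Radon and Legendre transforms,
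due to Brylinski and, in all characteristics, to Beilinson
\cite{Beilinson}.

\begin{proposition}\label{prop:reflexive}
The variety $\cC$ is also the conormal variety of $X^\vee$.
\end{proposition}

\begin{proof}
Let $\mathcal H\subset X\times\PP^\vee$ be the universal hyperplane
section, let $f\colon\mathcal H\to\PP^\vee$ be the projection, and put
$K=Rf_*\mathbb F_\ell$. The variety $\mathcal H$ is smooth, and $f$ is
smooth outside $\cC$. At $(x,H)\in\cC$ the image of $df$ is the tangent
space of the hyperplane $x^\perp$. Hence the singular support of $K$
lies in the union of the zero section and the cone over
$\cC\subset\PP(T^*\PP^\vee)$ \cite[Lemma~2.2(ii)]{Beilinson}. The same
is then true for each simple perverse constituent of $K$
\cite[Theorem~1.4(ii)]{Beilinson}.

Since $\codim X^\vee\ge2$, the complement of $X^\vee$ is simply
connected by purity, and $K$ is locally constant on it. So each
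constituent is either constant or supported in $X^\vee$. If all were
constant, then $\chi(f^{-1}(y^\perp))$ would not depend on $y\in\PP^N$.
But projection to $X$ shows that this number is $(N-1)\chi(X)$ for
$y\notin X$ and $(N-1)\chi(X)+1$ for $y\in X$.

Thus some constituent has irreducible support $S\subset X^\vee$. A
function vanishing on $S$ is not locally acyclic for this constituent.
Its singular support therefore contains the conormal spaces of $S$ at
general points, and the conormal variety of $S$ lies in $\cC$. Both are
irreducible of dimension $N-1$, so they are equal and $S=X^\vee$.
\end{proof}

Consequently, for a smooth point $H\in X^\vee$, the singular scheme of
$X\cap H$ is a linear space $L=L_H$ of dimension $k$, the
\emph{contact locus}. The Hessians of the tangent hyperplane sections
form a symmetric homomorphism
\[
 Q\colon p^*T_X\longrightarrow p^*\Omega_X(A+B),
\]
and at every point $dp$ identifies $\ker dq$ with $\ker Q$. As observed
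by Ein \cite[\S2]{Ein}, it follows that $N_{L/X}\simeq N_{L/X}^*(1)$.
Since $N_{L/X}$ is a subbundle of $\OO_L(1)^{N-k}$, we obtain, for every
line $l\subset L$,
\begin{equation}\label{eq:splitting}
 N_{L/X}|_l\simeq\OO(1)^m\oplus\OO^m,\qquad
 n=2m+k,\qquad -K_X\cdot l=m+k+1.
\end{equation}
Here $m\ge1$, because $X$ is not linear.

Let $\Lambda\subset\PP^N$ be a general linear subspace of codimension
$j\le k$. The conormal variety of $X\cap\Lambda\subset\Lambda$ is
$p^{-1}(X\cap\Lambda)$. By Bertini's theorem, for general $H\in X^\vee$
the singular scheme of $X\cap\Lambda\cap H$ is $L_H\cap\Lambda$. Thus
$X\cap\Lambda$ has defect $k-j$ and the same invariants $m$ and $c$.

\subsection{Degenerate contact loci}

Let $\cY$ be the normalization of the closure of the set of pairs
$(L_H,H)$ in $\Gr(k+1,N+1)\times\PP^\vee$. Let $\cS$ be the tautological
bundle on $\cY$. We have a $\PP^k$-bundle and a birational morphism
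\[
 \pi\colon\cU=\PP(\cS)\longrightarrow\cY,\qquad
 \rho\colon\cU\longrightarrow\cC.
\]
The sheaf $\ker Q$ is saturated of rank $k$. Put $\cL=\det\ker Q$. Let
$\fa$ be the ideal of zeros of $\cL\to\bigwedge^kp^*T_X$, and let
$Z\subset\cC$ be the subscheme it defines. Then $\codim Z\ge2$.

The relative tangent bundle $T_\pi$ is a subbundle of $\rho^*p^*T_X$
which generically equals $\ker Q$. Hence $\fa\OO_\cU=\OO(-D)$ for an
effective Cartier divisor $D$, and $\det T_\pi=\rho^*\cL(D)$. A linear
space through $x$ is determined by its tangent space at $x$, so $\cU$ is
finite over the blow-up of $\fa$. It is therefore the normalized
blow-up. In particular, $\cC\setminus Z\simeq\cU\setminus D$. Write
$Z_\nu=\rho(D_\nu)$ for the images of the irreducible components
of~$D$; their union is $Z$.

\begin{lemma}\label{lem:structure}
\leavevmode
\begin{enumerate}
\item[(a)] The divisor $D$ is pulled back from $\cY$.
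\item[(b)] On $\cC\setminus Z$, the form $Q$ induces an isomorphism
$G\simeq G^*(A+B)$, where $G=p^*T_X/T_\pi$.
\item[(c)] We have $\dim q(Z)\le\dim X^\vee-3$. If $k=1$, then
$\dim q(Z_\nu)\le N-1-2\codim Z_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The effective Cartier divisor $D$ misses a general fibre of $\pi$, which
gives (a).

Let $L$ be the fibre of $\pi$ over a point $y$ outside $\pi(D)$. Then
$\cY$ is smooth at $y$, and $q\rho$ factors through $\cY$. So the kernel
of $Q$ on $G|_L$ is the trivial bundle with fibre
$\ker(T_y\cY\to T\PP^\vee)$, say of rank $s$. The quotient has rank
$2m-s$ and, by \eqref{eq:splitting}, degree $m$. It is isomorphic to its
dual twisted by $\OO(1)$, so its rank is twice its degree. Hence $s=0$,
proving (b).

The fibre of $D_\nu\to Z_\nu$ over $(x,H)$ has dimension at least
$\codim Z_\nu-1\ge1$. It maps finitely onto a family of $k$-planes
through $x$. By (a), these planes lie in $Z_\nu\cap q^{-1}(H)$. So the
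fibres of $q|_{Z_\nu}$ have dimension at least $k+1$, and at least
$\codim Z_\nu$ if $k=1$. This gives (c).
\end{proof}

\section{A lower bound for positive duality defect}\label{sec:lower}

\subsection{A cycle annihilated by the hyperplane class}

By \eqref{eq:splitting}, a line in a contact locus has normal bundle
$\OO(1)^{m+k-1}\oplus\OO^m$ in $X$. These lines are therefore smooth
points of one irreducible component $\mathcal F$ of the scheme of lines
on $X$, and $\dim\mathcal F=n+m+k-2$. Let
$\varpi\colon\mathcal E\to\mathcal F$ be the universal line and
$\ev\colon\mathcal E\to X$ the evaluation map. The image of
$\mathcal E\times_{\mathcal F}\mathcal E$ is a symmetric correspondence
$\Delta\in\CH^m(X\times X)$, acting by
\[
 \Delta(\gamma)=\ev_*\varpi^*\varpi_*
 \bigl(\ev^*\gamma\cap[\mathcal E]\bigr).
\]

For general $(x,H)\in\cC$, the class $\Delta([x])\in\CH^m(X)$ is
represented by the cone $C_x$ swept out by the lines of $\mathcal F$
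through $x$, counted with multiplicities. We denote its numerical class
by~$C$. The cone lies in $X\cap H$, since its lines are tangent to $X$
at $x$. The scheme of lines through $x$ is smooth at each line of $L_H$,
because $H^1(N_{l/X}(-x))=0$. Hence, along $L_H\setminus\{x\}$, the cycle
$C_x$ is a smooth subvariety with multiplicity one.

\begin{proposition}\label{prop:alpha}
There is a class $\alpha\in\CH^{m+k}(X)$ with $h\alpha=0$ and
$\alpha\cdot C=1$.
\end{proposition}

\begin{proof}
Choose general linear subspaces $\Lambda,\Lambda_1$ of codimension $k$.
Put $X'=X\cap\Lambda$, so that $\dim X'=2m$. By
\S\ref{subsec:conormal}, a general tangent hyperplane section $X'\cap H$
has exactly one singular point, the ordinary double point
$x'=L_H\cap\Lambda$. So $p^{-1}(X')$ maps birationally onto the
hypersurface $X'^\vee\subset\Lambda^\vee$. Put
\[
 x=L_H\cap\Lambda_1,\qquad V_H=C_x\cdot\Lambda.
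\]
Then $V_H$ is an $m$-cycle on $X'\cap H$, with numerical class $C|_{X'}$
in $X'$. Near $x'$ it is a smooth subvariety with multiplicity one.

Let $\mathcal H'\subset X'\times\Lambda^\vee$ be the universal
hyperplane section of $X'$. As $H$ varies over a dense open subset of
$X'^\vee$, the $V_H$ form a cycle on $\mathcal H'$. Its closure
$\mathbf V$ has codimension~$m$. Since $\mathcal H'$ is a projective
bundle over $X'$, we can write
\[
 [\mathbf V]=\sum_j\gamma_jB^j,\qquad\gamma_j\in\CH^{m-j}(X').
\]
The cycle $\mathbf V$ misses a general fibre of
$\mathcal H'\to\Lambda^\vee$. So $\gamma_0$ restricts to zero on a
general hyperplane section of $X'$, and $h\gamma_0=0$.

A general pencil in $\Lambda^\vee$ meets $X'^\vee$ transversally at
general points. Its total space $\widetilde X'\subset\mathcal H'$ is
smooth of dimension $2m$. The restriction of $\mathbf V$ to
$\widetilde X'$ is the sum of the cycles $V_H$ over the singular fibres.
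Let $V$ be one of them. Since $B$ is trivial on a fibre,
\[
 \gamma_0\cdot C|_{X'}=\mathbf V\cdot V=(V\cdot V)_{\widetilde X'}.
\]

To compute this number, blow up the double point $x'$ in
$\widetilde X'$. Let $P\simeq\PP^{2m-1}$ be the exceptional divisor, and
let $\widehat V\subset\widehat Y$ be the strict transforms of $V$ and of
the fibre. The pullback of $V$ is $\widehat V+[\PP^m]$, with
$\PP^m\subset P$ \cite[Corollary~6.7.1]{Fulton}. Hence
$V\cdot V=\widehat V\cdot\widehat V+1$. The divisor $\widehat Y$ is
smooth, with normal bundle $\OO(-2P)$. It meets $P$ in a smooth quadric
of dimension $2m-2$, on which $\widehat V$ cuts out a linear space
$\PP^{m-1}$. This linear space has self-intersection $0$ or $1$ in the
quadric. Thus $\widehat V\cdot\widehat V$ is $0$ or $-2$, and
$V\cdot V=\pm1$.

We take for $\alpha$ the direct image of $\pm\gamma_0$ in $X$.
\end{proof}

\subsection{Poincar\'e duality modulo the hyperplane class}

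\begin{proof}[Proof of Theorem~\ref{thm:duality}]
The class $\Delta(\alpha)$ has codimension zero. By the symmetry of
$\Delta$, it equals $(\alpha\cdot C)[X]=[X]$.

By the projective bundle formula, we can write
$\ev^*\gamma=\varpi^*a+h\,\varpi^*b$. Here $a$ and $b$ are cohomology
classes or operational Chow classes on $\mathcal F$, according to the
nature of $\gamma$. Put $\xi=\ev^*\alpha\cap[\mathcal E]$. Since
$h\xi=0$, we have
\[
 \varpi^*\varpi_*(\ev^*\gamma\cap\xi)
 =\varpi^*a\cap\varpi^*\varpi_*\xi
 =(\ev^*\gamma-h\,\varpi^*b)\cap\varpi^*\varpi_*\xi.
\]
Pushing forward to $X$ gives
$\Delta(\alpha\gamma)\equiv\gamma\,\Delta(\alpha)=\gamma\pmod h$.

Thus $\gamma$ is divisible by $h$ if and only if $\alpha\gamma=0$. The
product $\alpha\gamma$ vanishes for dimension reasons if
$\gamma\in\CH^j(X)$ with $j>m$, or $\gamma\in H^j(X)$ with $j>2m$.
Finally, Poincar\'e duality on $X$ shows that the pairing
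$(\gamma,\gamma')\mapsto\int_X\alpha\gamma\gamma'$ is perfect on
$H^*(X)/(h)$.
\end{proof}

\begin{corollary}\label{cor:integral}
If $b_{2i}(X)=1$ for all $i\le j$, then the cohomology class of every
$\gamma\in\CH^j(X)$ lies in $\ZZ h^j$.
\end{corollary}

\begin{proof}
We use induction on $j$, the case $j=0$ being clear. For $j\ge1$ the
class of $\gamma$ lies in $\QQ_\ell h^j$, so $\alpha\gamma$ is
homologically trivial. By Theorem~\ref{thm:duality}, $\gamma$ is
homologous to $h\gamma'$ for some $\gamma'\in\CH^{j-1}(X)$.
\end{proof}

\subsection{The Euler characteristic}

The next inequality is the first assertion of Theorem~\ref{thm:main},
since $n=2m+k$.

\begin{proposition}\label{prop:lower}
We have $c\ge m+1$.
\end{proposition}

\begin{proof}
Suppose that $c\le m$, and let $r_j$ be the dimension of $H^*(X)/(h)$ in
degree $j$. Since $n-c>m$, Barth's theorem \eqref{eq:barth} gives
$r_j=0$ for $0<j\le m$. By Theorem~\ref{thm:duality},
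$r_0=r_{2m}=1$ and all other $r_j$ vanish.

Let $Y$ and $Y_2$ be general linear sections of $X$ of codimensions one
and two. The integers $v_1=b_{n-1}(Y)-b_{n-1}(X)$ and
$v_2=b_{n-2}(Y_2)-b_{n-2}(X)$ are nonnegative, and the Lefschetz
theorems give
\[
 \chi(X)=n+k+2,\quad
 \chi(Y)=n+k-(-1)^nv_1,\quad
 \chi(Y_2)=n+k-2+(-1)^nv_2.
\]
A general pencil of hyperplanes misses $X^\vee$. So the blow-up of $X$
along $Y_2$ is smooth over $\PP^1$, and $\chi(X)+\chi(Y_2)=2\chi(Y)$.
This says that $2v_1+v_2=0$. Hence $\chi(X)-\chi(Y)=2$.

Now we argue as in \cite[Lemma~1.2]{Fedorov}. We have $b_{2j}(X)=1$ for
$j<m$, so Corollary~\ref{cor:integral} gives
$c_j(\mathcal N)\in\ZZ h^j$ for $j<c$. Moreover,
$c_c(\mathcal N)=dh^c$. Hence $c(T_X)\in\ZZ[h]$, and $d$ divides
\[
 \int_X\frac{c(T_X)}{1+h}=\chi(X)-\chi(Y)=2.
\]
But $d\ge c+1\ge3$ by \eqref{eq:zak}, a contradiction.
\end{proof}

\section{Dual defective varieties with small Betti numbers}
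\label{sec:chern}

\subsection{The Chern character}\label{subsec:ch}

Assume that $b_2(X)=b_4(X)=1$. From now on, classes are compared in
cohomology unless stated otherwise. By \eqref{eq:splitting}, we have
$c_1(E)=mh$. Put $t=\binom{m+1}2$. Using Corollary~\ref{cor:integral},
define an integer $\varepsilon$ and a class $\vartheta\in H^6(X)$ by
\begin{equation}\label{eq:chernE}
 c_2(E)=(t-\varepsilon)h^2,\qquad
 c_3(E)=\Bigl(\tbinom{m+2}3-(m+1)\varepsilon\Bigr)h^3+\vartheta.
\end{equation}
Up to terms of degree at least four, Newton's formulas give
$\ch(E)=c+m(1-e^{-h})+(\varepsilon h^2+\vartheta/2)e^{-h/2}$. The normal
sequence then gives, to the same order,
\begin{equation}\label{eq:chT}
 \ch(T_X)=(m+k+1)e^h+m-1-(\varepsilon h^2+\vartheta/2)e^{h/2}.
\end{equation}
Lemma~\ref{lem:structure}(b) gives $c_1(G)=m(A+B)$. Therefore
\begin{equation}\label{eq:classes}
 c_1(\cL)=(k+1)A-mB,\qquad c_1(\cS)=D-mB.
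\end{equation}

For a class $\gamma$ of codimension $j$ on $\cC$ or on $\cU$, put
\[
 \av\gamma=\frac1{\deg X^\vee}\int\gamma\,B^{N-1-j}.
\]
Thus $\av{\gamma B}=\av\gamma$ and $\av{A^k}=1$. Also $\av\gamma=0$ if
$\gamma$ is pulled back from $\cY$, since $\dim\cY<N-1$.

\subsection{Intersection numbers in defect one}\label{subsec:numbers}

In this subsection and the next one we assume that
\begin{equation}\label{eq:standing}
 k=1,\qquad b_2(X)=b_4(X)=b_6(X)=1,\qquad m\ge4.
\end{equation}
Then $c\ge5$ by Proposition~\ref{prop:lower}. By
Corollary~\ref{cor:integral}, $\vartheta=\tau h^3$ with $\tau\in\ZZ$, and
every cycle of codimension two on $\cC$ is an integral combination of
$A^2$, $AB$ and $B^2$. Put
\[
 u_j=\av{A^{j+1}},\qquad z=m^2-u_2,\qquad
 \zeta=A^2-mAB+zB^2,\qquad w_j=\av{\zeta A^j}.
\]
The relation $A^2+c_1(\cS)A+c_2(\cS)=0$ on $\cU$ and \eqref{eq:classes}
show that
\[
 \zeta+AD=zB^2-c_2(\cS)
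\]
is pulled back from $\cY$. So is $D$, and therefore
\begin{equation}\label{eq:pullback}
 \av{(\zeta+AD)^aD^b}=0\qquad(a,b\ge0).
\end{equation}
Since $\rho_*D=0$, the case $(a,b)=(1,0)$ gives $w_0=0$, that is,
$u_1=m$. The definition of $z$ then gives $w_1=0$. A direct computation
yields
\begin{equation}\label{eq:hodge}
 z^2-mw_2=u_2^2-u_1u_3\ge0.
\end{equation}
The inequality is the Hodge index inequality for the nef classes $A$ and
$B$, which holds in every characteristic \cite[\S1.6]{Lazarsfeld}.

Suppose that $\codim Z_\nu=2$. By Lemma~\ref{lem:structure}(c),
$\av{Z_\nu}=\av{Z_\nu A}=0$. Hence
\begin{equation}\label{eq:betanu}
 [Z_\nu]=\beta_\nu\zeta,\qquad\beta_\nu\in\ZZ.
\end{equation}
The $\beta_\nu$ are nonzero and of the same sign, because $A+B$ is
ample. Let $\mu_\nu$ be the Samuel multiplicity of $\fa$ along $Z_\nu$.
By \cite[\S4.3]{Fulton},
\[
 -\rho_*D^2=\beta\zeta,\qquad
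 \beta=\sum_{\codim Z_\nu=2}\mu_\nu\beta_\nu.
\]
The cases $(a,b)=(2,0)$, $(0,3)$, $(1,2)$, $(2,1)$ of
\eqref{eq:pullback} now read
\begin{equation}\label{eq:D3}
 (\beta-1)w_2=0,\quad \av{D^3}=0,\quad \av{AD^3}=\beta w_2,\quad
 \av{A^2D^3}=2\beta(w_3-mw_2).
\end{equation}

\begin{lemma}\label{lem:epsilon}
We have $\varepsilon>0$.
\end{lemma}

\begin{proof}
On every fibre $l$ of $\pi$ in $\cC\setminus Z$ we have
$G|_l\simeq\OO(1)^m\oplus\OO^m$, by Lemma~\ref{lem:structure}(b) and the
argument for \eqref{eq:splitting}. So on $\cC\setminus Z$ there is a
subbundle $T^+\subset p^*T_X$ of rank $m+1$ containing $T_\pi$, such that
$(T^+/T_\pi)(-A)$ and $p^*T_X/T^+$ are pulled back from $\cY$. Write
$c_1(T^+)=(m+2)A-bB$. Then $(T^+/T_\pi)(-A)$ has rank $m$ and first
Chern class $(m-b)B$.

We compute $\av{\ch_2(T_X)}$ on the preimage of a general curve section
of $X^\vee$, which misses $Z$. Since $\av{(2A-mB)^2}=0$, the filtration
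gives $m^2/2+m-b$. Formula \eqref{eq:chT} gives
$m\bigl((m+2)/2-\varepsilon\bigr)$. Hence $b=m\varepsilon$.

Send $(x,H)$ to the linear space $\PP^{m+1}\subset\PP^N$ through $x$
with tangent space $T^+_{(x,H)}$. This is a morphism from
$\cC\setminus Z$ to a Grassmannian. It is not constant, since $X$ lies
in no $\PP^{m+1}$. The Pl\"ucker class pulls back to
$(m+2)A-c_1(T^+)=m\varepsilon B$, which is therefore the class of a
nonzero effective divisor on $\cC$.
\end{proof}

\subsection{A Chern character identity}

Consider the class
\[
 \Theta=2\Bigl[\bigl(\ch(\Omega_X)-\ch(\cL^{-1})\bigr)e^{(A+B)/2}\Bigr]_3.
\]
By \eqref{eq:chT} and \eqref{eq:classes},
\begin{equation}\label{eq:Theta}
 \Theta=(1+\tau)A^3-(2m+1+\varepsilon)A^2B+3tAB^2-\frac{2m+1}3\,tB^3.
\end{equation}
By Lemma~\ref{lem:structure}(b), the odd components of
$\ch(G^*)e^{(A+B)/2}$ vanish in the rational Chow ring of
$\cC\setminus Z$. So $\Theta$ is represented by a rational cycle
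supported on $Z$.

Let $\cC^\circ\subset\cC$ be the open set over which the fibres of
$\rho$ have dimension at most one. Its complement has codimension at
least three. Its components of codimension three are among the $Z_\nu$,
since their preimages are divisors.

\begin{lemma}\label{lem:identity}
Suppose that $\fa$ is a complete intersection at the generic point of
each $Z_\nu$ of codimension two. Then $Z\cap\cC^\circ$ is a local
complete intersection of codimension two, and $Q$ has corank at most
three on $\cC^\circ$. Moreover,
\begin{gather}
 \av\Theta=0,\qquad\av{\Theta A}=2w_2,\label{eq:two}\\
 (1+\tau-\beta)w_3+\bigl((2m+1)(\beta-1)-\varepsilon\bigr)w_2=0.
 \label{eq:third}
\end{gather}
\end{lemma}

\begin{proof}
The first assertion follows from a standard argument of Cowsik and Nori
\cite{CowsikNori}. At a point of $Z\cap\cC^\circ$ the ideal $\fa$ has
analytic spread at most two, so it has a reduction $(g_1,g_2)$. This is
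a regular sequence, since $\codim Z\ge2$. At each minimal prime the two
ideals are complete intersections of the same multiplicity, so they are
equal there. As $(g_1,g_2)$ is unmixed, it equals $\fa$.

It follows that
\[
 \mathcal G=\ker\bigl(p^*\Omega_X\twoheadrightarrow\fa\otimes\cL^{-1}\bigr)
\]
is locally free of rank $n-1$ on $\cC^\circ$. It equals $G^*$ outside
$Z$. The isomorphism of Lemma~\ref{lem:structure}(b) extends across $Z$,
so on $\cC^\circ$ the map $Q$ factors as
\[
 p^*T_X\longrightarrow\mathcal G^*\simeq\mathcal G(A+B)
 \longrightarrow p^*\Omega_X(A+B).
\]
The outer maps have rank at least $n-2$ at every point. So $Q$ has rank
at least $n-3$.

On $\cC^\circ$, the formula for the Segre class of $Z$ gives
\begin{equation}\label{eq:segre}
 -\rho_*D^2=[Z],\qquad \rho_*D^3=-c_1(N_{Z/\cC})\cap[Z].
\end{equation}
By the Riemann--Roch theorem for regular embeddings,
$\ch(\OO_Z)=[Z]+\frac12\rho_*D^3+\cdots$. The component of degree three
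of $\ch(\mathcal G)e^{(A+B)/2}$ vanishes in the rational Chow ring of
$\cC^\circ$. Hence
\[
 \Xi=\Theta+\beta\bigl((2m+1)B-3A\bigr)\zeta+\rho_*D^3
\]
is a rational combination of the $Z_\nu$ of codimension three. For these
we have $\dim q(Z_\nu)\le N-7$ by Lemma~\ref{lem:structure}(c). Thus
$\av{\Xi A^j}=0$ for $j\le2$. In view of \eqref{eq:D3}, the equations
$\av\Xi=\av{\Xi A}=0$ give \eqref{eq:two}, and $\av{\Xi\zeta}=0$ gives
\eqref{eq:third}.
\end{proof}

\begin{lemma}\label{lem:tau}
We have $\tau=0$, $w_2=0$, $\av\Theta=0$ and $z>t/3$.
\end{lemma}

\begin{proof}
We first check that \eqref{eq:two} always holds. If $w_2\ne0$, then
$\beta=1$ by \eqref{eq:D3}. So there is a single $Z_\nu$ of codimension
two, and $\mu_\nu=1$. Thus $\fa$ is the maximal ideal at its generic
point, and Lemma~\ref{lem:identity} applies. If $w_2=0$, then
$\av{Z_\nu A^2}=0$ for the $Z_\nu$ of codimension two, by
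\eqref{eq:betanu}. Together with Lemma~\ref{lem:structure}(c), this
gives $\dim q(Z)\le N-6$. Since $\Theta$ is supported on $Z$, we get
$\av\Theta=\av{\Theta A}=0$, which is \eqref{eq:two}.

By \eqref{eq:Theta}, the equation $\av\Theta=0$ reads
\[
 (1+\tau)u_2=m\varepsilon+\binom m2.
\]
As $u_2\ge0$ and $\varepsilon>0$, we obtain $\tau>-1$. Using
\eqref{eq:hodge}, we can rewrite the equation
$m\av{\Theta A}-u_2\av\Theta=2mw_2$ as
\begin{equation}\label{eq:quadratic}
 (1-\tau)(z^2-mw_2)=2z^2-3tz+\frac{m(2m+1)}3\,t.
\end{equation}
The right-hand side is a quadratic polynomial in $z$ with discriminant
$tm(11-5m)/6<0$, so it is positive. By \eqref{eq:hodge}, $\tau<1$. Since
$\tau$ is an integer, $\tau=0$.

If $w_2\ne0$, then $\beta=1$, and \eqref{eq:third} gives
$\varepsilon=0$, contrary to Lemma~\ref{lem:epsilon}. So $w_2=0$. Now
\eqref{eq:quadratic} becomes $3tz=z^2+m(2m+1)t/3$. Hence
$z\ge m(2m+1)/9>t/3$.
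\end{proof}

\subsection{Completion of the argument}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
Suppose that $k>0$. Theorem~\ref{thm:duality} and the hard Lefschetz
theorem give $b_{2m}(X)\ge2$, so $m\ge4$. Replace $X$ by a general
linear section of codimension $k-1$. By \S\ref{subsec:conormal} and the
weak Lefschetz theorem, \eqref{eq:standing} then holds. Thus
Lemma~\ref{lem:tau} applies. Let $\Pi$ be a general plane in a general
fibre $p^{-1}(x)$.

We first show that $Z$ has a component of codimension two. Otherwise
$\Pi$ misses $Z$, and the threefold $S=\Pi\times_\cY\cU$ maps to
$\cC\setminus Z$. Hence $\Theta\cdot S=0$. The pullback of $\cS$ to
$\Pi$ has a trivial line subbundle, given by the point $x$. So
$A^2=mAB$ on $S$, and the degrees of $A^3$, $A^2B$, $AB^2$, $B^3$ on $S$
are $m^2$, $m$, $1$, $0$. Therefore
\[
 0=\Theta\cdot S-\av\Theta=m^2-u_2=z,
\]
contradicting $z>t/3$.

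Next we verify the hypothesis of Lemma~\ref{lem:identity}. By
\eqref{eq:classes}, the finite scheme $Z\cap\Pi$ is cut out by forms of
degree $m$. On a general line $l\subset\Pi$, the bundle $G$ is globally
generated and isomorphic to $G^*(1)$. So it is $\OO(1)^m\oplus\OO^m$,
and $H^1(G^*|_l)=0$. The exact sequence
\[
 0\longrightarrow G^*|_l\longrightarrow\OO_l^{\,n}
 \longrightarrow\OO_l(m)\longrightarrow0
\]
shows that our forms restrict to a spanning set of $H^0(\OO_l(m))$.
Hence $Z\cap\Pi$ has length at most $1+2+\dots+m=t$. Let $\lambda_\nu$
be the length of $Z$ at the generic point of a component $Z_\nu$ of
codimension two. Since $Z_\nu\cdot\Pi=\beta_\nu z\ge0$, we have
$\beta_\nu\ge1$ and
\[
 \sum_\nu\lambda_\nu\beta_\nu z\le t.
\]
As $z>t/3$, each $\lambda_\nu$ is at most two. An ideal of colength at
most two in a regular local ring is a complete intersection. So
Lemma~\ref{lem:identity} applies.

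Since $w_2=0$, the fibres of $q$ on each $Z_\nu$ of codimension two have
dimension at least three. On $\cC^\circ$ the Zariski tangent spaces of
the fibres of $q$ have dimension at most three, by the bound on the
corank of $Q$. So the general fibre of $q|_{Z_\nu}$ has dimension three,
and $w_3>0$. Now \eqref{eq:third} gives $\beta=1$. Thus $Z$ has a single
component $Z_1$ of codimension two, and $[Z_1]=\zeta$. The scheme
$Z\cap\cC^\circ$ is a generically reduced local complete intersection,
so it equals the variety $Z_1\cap\cC^\circ$.

We have $\dim q(Z_1)=N-6$. Let $F$ be a general fibre of
$Z_1\to q(Z_1)$. The components of $\cC\setminus\cC^\circ$ of
codimension three have images of dimension at most $N-7$, and the other
components have dimension at most $N-5$. Hence
$\dim(F\setminus\cC^\circ)\le1$. The curve $\Gamma$ cut out on $F$ by two
general members of $|A|$ therefore lies in $\cC^\circ$. Along $\Gamma$,
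the scheme-theoretic fibre of $q$ is smooth and equal to $F$, by the
bound on its tangent spaces. By generic flatness, $Z_1\to q(Z_1)$ is
smooth along $\Gamma$. We compute $K_F\cdot\Gamma$ in two ways.

The form $Q$ is nondegenerate on $N_{F/X}$ along $\Gamma$. This bundle
has rank $2m-2$, so its degree on $\Gamma$ is $(m-1)\deg\Gamma$. Since
$K_X=-(m+2)h$, adjunction in $X$ gives
\[
 K_F\cdot\Gamma=-3\deg\Gamma.
\]
On the other hand, $\av{Z_1A^3}=w_3$, and $\av{A^2D^3}=2w_3$ by
\eqref{eq:D3}. So \eqref{eq:segre} gives
$c_1(N_{Z/\cC})\cdot\Gamma=-2\deg\Gamma$. Since $K_\cC=-2A-cB$,
adjunction in $\cC$ gives
\[
 K_F\cdot\Gamma=K_\cC\cdot\Gamma+c_1(N_{Z/\cC})\cdot\Gamma=-4\deg\Gamma.
\]
This is a contradiction.
\end{proof}

\section{The duality defect conjecture}\label{sec:end}

\subsection{The case of dimension nine and codimension four}

Over $\CC$ the following result is \cite[Proposition~1.4]{Fedorov},
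where it is deduced from a classification theorem. We give a numerical
proof.

\begin{proposition}\label{prop:nine}
A smooth irreducible nondegenerate ninefold in $\PP^{13}$ has duality
defect zero.
\end{proposition}

\begin{proof}
Suppose that $k>0$. By \eqref{eq:zak} and Proposition~\ref{prop:lower},
both $k$ and $m$ are at most three. As $2m+k=9$, we have $m=k=3$. By
\eqref{eq:barth}, $b_2(X)=b_4(X)=1$, so \S\ref{subsec:ch} applies.

We compute modulo numerical equivalence on the preimage of a general
curve section of $X^\vee$. By Lemma~\ref{lem:structure}, it misses $Z$
and is a $\PP^3$-bundle over a curve. There $B^2=0$ and
$\ch(\cS)=4-3B$, so $\av{A^3B}=1$ and $\av{A^4}=3$. Since
$\ch(T_\pi)=\ch(\cS)e^A-1$, formula \eqref{eq:chT} gives, in degrees at
most three,
\[
 \ch(G)e^{-(A+B)/2}
 =3e^{(A+B)/2}+3e^{-(A+B)/2}-(\varepsilon A^2+\vartheta/2)e^{-B/2}.
\]
The component of degree three vanishes by Lemma~\ref{lem:structure}(b).
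Hence $\vartheta=\varepsilon A^2B$, and \eqref{eq:chernE} gives
\[
 c_1(E)=3A,\qquad c_2(E)=(6-\varepsilon)A^2,\qquad
 c_3(E)=(10-4\varepsilon)A^3+\varepsilon A^2B.
\]
The bundle $E^*(B)$ of rank four has a nowhere vanishing section on
$\cC$, so $c_4(E)=c_3(E)B$. The self-intersection formula
$c_4(\mathcal N)=dh^4$ now gives
\[
 3d=\sum_{j=0}^4\av{c_j(E)A^{4-j}}
 =3+9+(18-3\varepsilon)+(30-11\varepsilon)+(10-4\varepsilon)
 =70-18\varepsilon.
\]
This is impossible modulo $3$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality $k\ge n-2c+2$ is Proposition~\ref{prop:lower}. If
$n\ge c+6$, then \eqref{eq:barth} gives $b_2(X)=b_4(X)=b_6(X)=1$,
contradicting Theorem~\ref{thm:betti}. Hence $n\le c+5$.

Suppose that $n>2c$. Then $2c<c+5$, so $c\le4$. On the other hand,
\eqref{eq:zak} and Proposition~\ref{prop:lower} give
$2c<n=2m+k\le3c-3$, so $c\ge4$. Thus $(n,c)=(9,4)$, which is excluded by
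Proposition~\ref{prop:nine}.
\end{proof}

\end{document}
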